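\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\bI}{{\mathbf I}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\cs}{\text{\rm c}}
\newcommand{\al}{\alpha}
\newcommand{\del}{\delta}
\newcommand{\eps}{\epsilon}
\newcommand{\gam}{\gamma}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\Sig}{\Sigma}
\renewcommand{\rho}{\varrho}
\renewcommand{\d}{\partial}
\newcommand{\on}{\mathbin{\llcorner}}
\newcommand{\sub}{\subset}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

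\title[Logarithmic isoperimetric inequalities]{Logarithmic isoperimetric inequalities in Hadamard spaces of finite asymptotic rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov's isoperimetric gap conjecture predicts linear filling inequalities in a Hadamard space from the asymptotic rank $\nu$ on. Peteranderl proved them for spaces of finite asymptotic Nagata dimension, and Stadler showed that in general a logarithmic factor may be lost. We prove that in every Hadamard space of finite asymptotic rank, the loss is at most a power of the logarithm. A $k$-cycle of large mass $v$ has a filling of mass $O(v(\log v)^{\nu-1})$ if $k=\nu$, and of mass $O(v(\log v)^{\nu-1+\delta})$ for every $\delta>0$ if $k>\nu$. For $k=\nu=2$ this is optimal. The same proof gives a linear inequality for spaces with finite asymptotic dimension or with property~A.
\end{abstract}

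\maketitle

\section{Introduction}

An isoperimetric filling inequality bounds the least volume of a $(k+1)$-chain with prescribed boundary in terms of the volume of that boundary. In Euclidean spaces of dimension greater than $k$ the optimal exponent is $1+1/k$, whereas in hyperbolic spaces it is $1$. The passage from one behavior to the other reflects the size of the flat pieces of the ambient space.

This paper concerns Hadamard spaces, that is, complete $\CAT(0)$ spaces~\cite{BriH}. Completeness will always be understood. We work with the groups $\bI_{k,\cs}(X)$ of compactly supported integral currents, and write $\M$ for mass and $\Fill(T)$ for the least mass of a filling of a cycle $T$. By results of Gromov~\cite{Gro-FRM} and Wenger~\cite{Wen-EII}, all $k$-cycles in a $\CAT(0)$ space satisfy
\[
\Fill(T)\le\gam_k\,\M(T)^{1+1/k}.
\]
(The sharp constant was found recently~\cite{OAI,Lyt}; we will not need it.)
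Gromov~\cite[p.~128]{Gro-AI} conjectured that for proper cocompact spaces the exponent drops to $1$ once $k$ reaches the rank. The appropriate notion for a general $\CAT(0)$ space is the {\em asymptotic rank} $\nu$, the supremum of the dimensions of Euclidean balls in its asymptotic cones. Wenger~\cite{Wen-AR} showed that the exponent $1+1/k$ is optimal for $k<\nu$, and that $\Fill(T)=o(\M(T)^{1+1/k})$ for $k\ge\nu$. For $\nu=1$ he obtained the exponent $1+\del$ for every $\del>0$.

For $\nu=2$, Dru\c{t}u, Lang, Papasoglu and Stadler~\cite{DLPS} reached the exponent $1+\del$ for surfaces of bounded genus in proper spaces. Lang, Stadler and Urech~\cite[Theorem~1.1]{LSU} did so for all cycles of dimension $k\ge2$, provided that $X$ has finite asymptotic Nagata dimension, and asked whether this hypothesis can be removed. Under the same hypothesis, Peteranderl~\cite[Theorem~1.2]{Pet} then proved the linear inequality for all $k\ge\nu$ in every rank. On the other hand, Stadler~\cite[Theorem~1]{Sta-F} constructed for each $\nu\ge2$ a proper $\CAT(0)$ space of asymptotic rank $\nu$ containing $\nu$-cycles of arbitrarily large mass with
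\begin{equation}\label{eq:lower}
\Fill(T)\ge c\,\M(T)\log\M(T).
\end{equation}
For general cycles in general spaces with $\nu\ge2$, the best upper bound we are aware of is still Wenger's $o(\M(T)^{1+1/k})$. Our main result narrows this gap to a power of the logarithm.

\begin{Thm}\label{Thm:main}
Let $k\ge\nu\ge1$ be integers, and let $X$ be a $\CAT(0)$ space of asymptotic rank at most $\nu$. Put $\del=0$ if $k=\nu$, and let $\del>0$ be arbitrary if $k>\nu$. Then every cycle $T\in\bI_{k,\cs}(X)$ is the boundary of some $V\in\bI_{k+1,\cs}(X)$ with
\[
\M(V)\le C\,\M(T)\,\bigl(\log(2+\M(T))\bigr)^{\nu-1+\del},
\]
where $C$ depends only on $X$, $k$, $\nu$, and $\del$.
\end{Thm}

Thus the theorem of Lang, Stadler and Urech holds without its dimension hypothesis, in every rank, and with a logarithmic factor in place of $\M(T)^\del$. For $k=\nu=2$ the bound is $C\,\M(T)\log(2+\M(T))$, which is optimal by~\eqref{eq:lower}. For $\nu=2$ and $k\ge3$ the exponent of the logarithm is optimal up to $\del$, as a variant of Stadler's example shows (Proposition~\ref{Pro:lower}).

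The logarithms enter at a single place, where currents are cut into pieces with small boundary. They disappear if $X$ is {\em uniformly locally amenable}, a condition due to Brodzki, Niblo, \v{S}pakula, Willett and Wright~\cite{Bro+} and recalled in Section~\ref{sect:rank}.

\begin{Thm}\label{Thm:linear}
Let $k\ge\nu\ge1$, and let $X$ be a uniformly locally amenable $\CAT(0)$ space of asymptotic rank at most $\nu$. Then there is a constant $C$ such that $\Fill(T)\le C\,\M(T)$ for all cycles $T\in\bI_{k,\cs}(X)$.
\end{Thm}

Here are some cases to which the two theorems apply.
\begin{enumerate}
\item[(A)] Theorem~\ref{Thm:main} covers all Hadamard manifolds. It also covers all proper cocompact $\CAT(0)$ spaces, where $\nu$ is the maximal dimension of a flat~\cite{Kle,Wen-AR}. So Gromov's conjecture holds up to a power of the logarithm.
\item[(B)] Spaces of finite asymptotic dimension are uniformly locally amenable. Hence, for compactly supported cycles, Peteranderl's theorem remains true without any control on the size of the coverings.
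\item[(C)] If a group with property~A acts properly and cocompactly by isometries on a proper $\CAT(0)$ space $X$, then Theorem~\ref{Thm:linear} gives Gromov's conjecture for $X$. Linear groups have property~A~\cite{GueHW}.
\end{enumerate}
By~\cite[Corollary~1.3]{Sta-L}, both theorems also hold for fillings of Lipschitz cycles by Lipschitz chains.

We now outline the proof, which is an induction on the rank. In Section~\ref{sect:corners} we introduce {\em $j$-corners}. Such a corner consists of an intersection $K$ of $j$ convex sets and a point $p$ whose distance from $K$ drops by a definite factor if any one of the sets is omitted. The points of $K$ that are almost critical for the distance from $p$ form a {\em section} of the corner. Sections behave like spaces of rank $\nu-j$. They are finite-scale substitutes for Leeb's spaces of strong asymptote classes~\cite{Lee}. The rank hypothesis is used only once, through a coarse Helly theorem, to show that the sections of $\nu$-corners are uniformly bounded.

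In Section~\ref{sect:decomp} we cut a current of mass $v$ into pieces of diameter $O(\log v)$ with small total boundary. Section~\ref{sect:main} contains the induction. To fill a cycle in a section of a $j$-corner, we slice an almost minimizing filling by concentric spheres and cut the slices into pieces. After projection to a smaller ball, the boundary of each piece lies in a section of a $(j+1)$-corner, where it can be filled efficiently. This replaces the slices by much smaller ones, and a small multiple of the filling volume can then be absorbed. An absorption of this kind is also the last step in~\cite{Pet}, where the small factor comes from a simplicial approximation and Wenger's sub-Euclidean inequality; we use neither. Section~\ref{sect:lower} gives the examples.

We do not know whether the exponent $\nu-1$ can be lowered for $\nu\ge3$, or whether $\del$ is needed for $k>\nu$. The linear inequality for arbitrary cocompact spaces is not settled here.

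\section{Asymptotic rank and local amenability}\label{sect:rank}

We write $B(x,r)$ for closed balls and $N_r(E):=\{x:d(x,E)\le r\}$. A $\CAT(0)$ space $X$ has {\em asymptotic rank} at least $m$ if there are subsets $E_i\sub X$ and numbers $r_i\to\infty$ such that $(E_i,d/r_i)$ converges to the unit ball of $\R^m$ in the Gromov--Hausdorff sense.

We use the following part of~\cite[Theorem~A]{Kle}: if a $\CAT(0)$ space contains a compact set of covering dimension at least $m$, then suitably rescaled subsets of it converge to the unit ball of $\R^m$. It yields a coarse form of Helly's theorem; compare~\cite{Kle,Iva} for the exact form.

\begin{Lem}\label{Lem:helly}
Let $X$ be a $\CAT(0)$ space of asymptotic rank at most $\nu$. For every $\eps>0$ there is an $R_0$ with the following property. Let $C_0,\dots,C_{\nu+1}$ be convex sets, and let $q_0,\dots,q_{\nu+1}$ be points in a ball of radius $R\ge R_0$ such that $q_l\in C_i$ whenever $l\ne i$. Then some point of $X$ is within distance $\eps R$ of every $C_i$.
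\end{Lem}

\begin{proof}
Otherwise take counterexamples with $R\to\infty$, rescale by $1/R$, and pass to an ultralimit based at the centers of the balls. We get a $\CAT(0)$ space $X'$, closed convex sets $C_i'$ without a common point, and points $q_l'$ with $q_l'\in C_i'$ for $l\ne i$. Let $\Delta$ be the standard $(\nu+1)$-simplex, and let $\Delta_i$ be the facet on which the $i$-th coordinate vanishes. Iterated geodesic coning of the $q_l'$ gives a continuous map $\sigma\colon\Delta\to X'$ with $\sigma(\Delta_i)\sub C_i'$. Define $g\colon X'\to\Delta$ by normalizing the vector $(d(\cdot,C_i'))_i$ to have sum $1$. Then $g\circ\sigma$ maps each $\Delta_i$ into itself, so its restriction to $\d\Delta$ has degree one.

If $\sigma(\Delta)$ had covering dimension at most $\nu$, the restriction of $g$ to $\sigma(\d\Delta)$ would extend to a map from $\sigma(\Delta)$ to the $\nu$-sphere $\d\Delta$, contradicting the degree. Hence rescaled subsets of $X'$, which we may take finite, converge to the unit ball of $\R^{\nu+1}$. Each of them is a limit of subsets of $X$ rescaled by factors tending to $0$. Thus $X$ has asymptotic rank greater than $\nu$, a contradiction.
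\end{proof}

We call $X$ {\em uniformly locally amenable} if for every $\eps>0$ there is a number $s(\eps)$ such that every non-zero finite Borel measure $\mu$ concentrated on a compact set admits a Borel set $E$ with
\[
\diam(E)\le s(\eps),\qquad\mu(E)>0,\qquad\mu(N_1(E))\le(1+\eps)\,\mu(E).
\]
This is a version of the property $\mathrm{ULA}_\mu$ of~\cite{Bro+} for spaces that need not be discrete. It holds in the following two cases.

\begin{enumerate}
\item[(I)] {\em Finite asymptotic dimension.} Suppose that there is an $n$ such that for every integer $h\ge1$, the space $X$ has a uniformly bounded covering in which each ball of radius $h+1$ meets at most $n+1$ members. Finitely many members $E_i$ cover the support of $\mu$, and
\[
\sum_i\mu(N_h(E_i))\le(n+1)\,\mu(X)\le(n+1)\sum_i\mu(N_0(E_i)).
\]
So $0<\mu(N_h(E_i))\le(n+1)\,\mu(N_0(E_i))$ for some $i$. If $(n+1)^{1/h}\le1+\eps$, one of the sets $N_t(E_i)$, $t=0,\dots,h-1$, is as required.
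\item[(II)] {\em Property A.} Suppose that $X$ contains a discrete subset $X_0$ of bounded geometry with property~A, and that a Borel map $\pi\colon X\to X_0$ moves points by at most $c$. By~\cite[Proposition~3.2]{Bro+}, there is a set $F\sub X_0$ of diameter bounded in terms of $\eps$ and $c$ such that the measure $\mu'=\pi_\#\mu$ satisfies $0<\mu'(N_{2c+2}(F))\le(1+\eps)\,\mu'(F)$. Take $E=\pi^{-1}(F)$. In the situation of (C), an orbit serves as $X_0$.
\end{enumerate}

\section{Metric currents}\label{sect:currents}

Let $X$ be a $\CAT(0)$ space. We use the integral currents of Ambrosio and Kirchheim~\cite{AmbK}, with the notation of~\cite[Section~3]{LSU}. In particular, $\|T\|$ is the mass measure of $T$, and $T\on E$ is the restriction of $T$ to a Borel set $E$. An {\em $m$-cycle} is a current $T\in\bI_{m,\cs}(X)$ with $\d T=0$, or with $T(1)=0$ if $m=0$. The filling volume $\Fill$ is subadditive on cycles. If $f\colon X\to X$ is $L$-Lipschitz, then $\M(f_\#T)\le L^m\,\M(T)$ and $\Fill(f_\#T)\le L^{m+1}\Fill(T)$.

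Let $U\in\bI_{m,\cs}(X)$, $m\ge1$, and let $g\colon X\to\R$ be $1$-Lipschitz. For almost every $u$, the current $U\on\{g\le u\}$ is integral, and the {\em slice}
\[
\langle U,g,u\rangle:=\d(U\on\{g\le u\})-(\d U)\on\{g\le u\}
\]
is an integral current supported in $\spt(U)\cap\{g=u\}$. Moreover,
\begin{equation}\label{eq:coarea}
\int_a^b\M(\langle U,g,u\rangle)\,du\le\|U\|(\{a<g<b\});
\end{equation}
see~\cite[Theorems~5.6 and~5.7]{AmbK}. There is a constant $c_m>0$ such that every integer rectifiable $m$-current $U$ satisfies
\begin{equation}\label{eq:density}
\liminf_{r\to0}\,r^{-m}\,\|U\|(B(x,r))\ge c_m\quad\text{for $\|U\|$-almost every $x$};
\end{equation}
see~\cite[Section~9]{AmbK} and~\cite[Theorem~9]{Kir}. We will need three further results.

\begin{Thm}[fillings]\label{Thm:fill}
Let $T$ be an $m$-cycle supported in $B(x,r)$, $m\ge0$. Then $T$ has a filling of mass $\Fill(T)$ supported in $B(x,r)$, and $\Fill(T)\le r\,\M(T)$. If $m\ge1$, then also $\Fill(T)\le\gam_m\,\M(T)^{1+1/m}$, where $\gam_m\ge1$ depends only on $m$.
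\end{Thm}

See~\cite[Theorems~1.2 and~1.6]{Wen-EII} and~\cite[Theorem~4.1]{Wen-FI}. The support condition is achieved by projecting to the ball. For $m=0$, a minimizing filling is a sum of geodesic segments.

\begin{Pro}[homotopies]\label{Pro:homotopy}
Let $\Sig\in\bI_{m,\cs}(X)$, $m\ge1$, and let $f\colon X\to X$ be $L$-Lipschitz, $L\ge1$, with $d(x,f(x))\le r$ on $\spt(\Sig)$. Then $f_\#\Sig-\Sig=\d H+Q$ for integral currents $H,Q$ with compact support in $N_r(\spt(\Sig))$ and
\[
\M(H)\le(m+1)L^m r\,\M(\Sig),\qquad\M(Q)\le mL^{m-1}r\,\M(\d\Sig).
\]
\end{Pro}

These are the currents swept out by $\Sig$ and $\d\Sig$ under the geodesic homotopy; see~\cite[Proposition~3.4 and Lemma~3.5]{BasWY}.

\begin{Thm}[curves]\label{Thm:curves}
Every $\Sig\in\bI_{1,\cs}(X)$ is a countable sum of currents $\Sig_i$ induced by injective Lipschitz arcs and loops in $\spt(\Sig)$, with $\M(\Sig)=\sum_i\M(\Sig_i)$ and $\M(\d\Sig)=\sum_i\M(\d\Sig_i)$.
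\end{Thm}

See~\cite[Theorem~5.3]{BonDP}. The mass of $\Sig_i$ is the length of the curve.

\section{Corners}\label{sect:corners}

Throughout this section, $X$ is a $\CAT(0)$ space of asymptotic rank at most $\nu$, where $\nu\ge1$. We write $[x,y]_t$ for the point of the geodesic $[x,y]$ at distance $t\,d(x,y)$ from $x$. Recall the quadrilateral inequality
\begin{equation}\label{eq:quad}
d(x,z')^2-d(x,z)^2+d(x',z)^2-d(x',z')^2\le2\,d(x,x')\,d(z,z')
\end{equation}
(see~\cite[Section~1.2]{Bac}). For $u=[x,p]_t$ and $w=[x,q]_s$, triangle comparison gives
\begin{equation}\label{eq:hinge}
d(u,w)^2\le d(x,u)^2+d(x,w)^2-st\bigl(d(x,p)^2+d(x,q)^2-d(p,q)^2\bigr).
\end{equation}

Let $j\ge1$ and $\al\in(0,1/2]$. A {\em $(j,\al)$-corner of size $R>0$} consists of a point $p$ and convex $1$-Lipschitz functions $f_1,\dots,f_j$ on $X$ such that the set $K:=\{f_1\le0,\dots,f_j\le0\}$ is at distance $R$ from $p$, and there exist points $q_0,\dots,q_j$ with
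\begin{enumerate}
\item[(C1)] $d(p,q_l)\le(1-\al)R$ and $f_i(q_l)\le0$ for all $i\ne l$, for $l=1,\dots,j$;
\item[(C2)] $d(p,q_0)\le2R$ and $f_i(q_0)\le-\al R$ for all $i$.
\end{enumerate}
The {\em apex} $o$ is the point of $K$ nearest to $p$. For $\eta>0$, the {\em $\eta$-section} is the closed set
\[
S_\eta:=\{x\in K:\ d(p,x)^2-d(p,z)^2\le2\eta R\,d(x,z)\ \text{for all }z\in K\}.
\]
It contains $o$. Since $d(p,x)^2\ge R^2+d(o,x)^2$ on $K$, taking $z=o$ shows that
\begin{equation}\label{eq:section}
d(o,x)\le2\eta R\quad\text{and}\quad R\le d(p,x)\le(1+2\eta)R\qquad\text{for }x\in S_\eta.
\end{equation}
By a {\em $(0,\al)$-corner} we mean just a point $o\in X$, and in this case we put $K:=S_\eta:=X$.

\begin{Lem}\label{Lem:size}
For every $\al$, the sizes of the $(\nu+1,\al)$-corners in $X$ are bounded.
\end{Lem}

\begin{proof}
Consider such a corner of size $R$. The points $q_l$ lie in $B(p,2R)$, and together with the sets $C_0:=B(p,(1-\al)R)$ and $C_i:=\{f_i\le0\}$ they satisfy the incidence condition of Lemma~\ref{Lem:helly}. If $R$ is large, the lemma with $\eps=\al^2/8$ gives a point $z$ with $d(p,z)\le(1-\al+\al^2/4)R$ and $f_i(z)\le\al^2R/4$ for all $i$. By (C2) and convexity, $z':=[z,q_0]_{\al/4}$ belongs to $K$, and $d(p,z')\le(1-\al/2+\al^2/4)R<R$. This is impossible.
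\end{proof}

Sections need not be convex. The next lemma compensates for this, and it is important that its constants are absolute. The maps $J_\lam$ in the proof are the usual resolvents of a convex function~\cite[Section~2.2]{Bac}.

\begin{Lem}\label{Lem:retract}
For every corner and every $\eta>0$ there is a $5$-Lipschitz map $\rho\colon X\to S_{2\eta}$ with $d(x,\rho(x))\le4\,d(x,S_\eta)$ for all $x\in X$.
\end{Lem}

\begin{proof}
For $j=0$ take the identity. Let $j\ge1$. For $x\in X$ and $\lam\ge0$, let $z=J_\lam(x)$ be the minimizer of $d(x,\cdot)^2+\lam\,d(p,\cdot)^2$ on $K$. By strong convexity,
\begin{equation}\label{eq:strong}
d(x,z')^2+\lam\,d(p,z')^2\ge d(x,z)^2+\lam\,d(p,z)^2+d(z,z')^2
\end{equation}
for all $z'\in K$. With the triangle inequality this gives
\[
\lam\bigl(d(p,z)^2-d(p,z')^2\bigr)\le2\,d(x,z)\,d(z,z').
\]
Hence, if $\lam>0$ and $d(x,z)\le\tau\lam R$, then $z\in S_\tau$.

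Now let $z'=J_{\lam'}(x')$ with $\lam'\ge\lam$. Adding the inequalities~\eqref{eq:strong} for $z$ and for $z'$ and using~\eqref{eq:quad}, we get
\[
2\,d(z,z')^2\le2\,d(x,x')\,d(z,z')+(\lam'-\lam)\bigl(d(p,z)^2-d(p,z')^2\bigr).
\]
Therefore
\begin{equation}\label{eq:resolvent}
d(J_\lam(x),J_{\lam'}(x'))\le d(x,x')+(\lam'-\lam)\tau R\qquad\text{if }J_\lam(x)\in S_\tau.
\end{equation}
Since $J_0$ fixes every $y\in S_\eta$, it follows that $d(y,J_\lam(x))\le d(y,x)+\lam\eta R$. Thus $d(x,J_\lam(x))\le2\,d(x,S_\eta)+\lam\eta R$.

Put $\lam(x):=2\,d(x,S_\eta)/(\eta R)$ and $\rho(x):=J_{\lam(x)}(x)$. Then
\[
d(x,\rho(x))\le4\,d(x,S_\eta)=2\eta\,\lam(x)R.
\]
So $\rho(x)\in S_{2\eta}$ if $\lam(x)>0$, and $\rho(x)=x\in S_\eta$ otherwise. Finally, \eqref{eq:resolvent} with $\tau=2\eta$ shows that $\rho$ is $5$-Lipschitz.
\end{proof}

We now fix the constants
\[
\al_0:=\frac12,\qquad A_j:=\frac{100}{\al_j},\qquad\al_{j+1}:=\frac1{32A_j^2},\qquad\eta_j:=\frac1{32A_j}.
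\]
From here on, a {\em $j$-corner} is a $(j,\al_j)$-corner. New corners arise by intersecting $K$ with a ball around the apex.

\begin{Pro}\label{Pro:extend}
Consider a $j$-corner, $j\ge0$, and numbers $W>0$ and $c\ge7W$. There is a $1$-Lipschitz map $\Pi\colon X\to X$ such that for every $x\in S_{4\eta_j}$ with $c+W\le d(o,x)\le c+2W$,
\begin{enumerate}
\item[\rm(1)] $d(x,\Pi(x))\le5A_jW$;
\item[\rm(2)] there is a $(j+1)$-corner of size at least $W$ whose $\tau$-section contains $\Pi(B(x,\tau W))$ for every $\tau>0$.
\end{enumerate}
\end{Pro}

\begin{proof}
Write $\al=\al_j$, $A=A_j$, and $\eta=4\eta_j=1/(8A)$. We may assume that a point $x$ as in the statement exists. Put $f_{j+1}:=d(o,\cdot)-c$ and $K':=K\cap B(o,c)$. If $j=0$, let $\beta$ be the identity of $X$. If $j\ge1$, then $8W\le2\eta R$ by~\eqref{eq:section}, so $AW/R<1$, and we put $\beta(y):=[y,p]_{AW/R}$. Let $\Pi$ be $\beta$ followed by the nearest point projection to $K'$. Both maps are $1$-Lipschitz and independent of $x$.

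Fix $x$, and put $p':=\beta(x)$, $a:=d(x,p')$, and $R':=d(p',K')$. We claim that $p',f_1,\dots,f_{j+1}$ is a $(j+1)$-corner, with
\begin{equation}\label{eq:newsize}
a\le2AW\quad\text{and}\quad W\le R'\le3AW.
\end{equation}
For $j=0$ we have $a=0$ and $R'=d(o,x)-c\in[W,2W]$. We can take $q_1':=x$, and for $q_0'$ the point of $[x,o]$ at distance $2R'$ from $x$.

Let $j\ge1$. By~\eqref{eq:section}, $AW\le a\le2AW$. Since $[x,o]\sub K$, we have $R'\le a+2W\le3AW$. Let $z\in K'$, so that $d(x,z)\ge W$. As $x\in S_\eta$ and $[x,z]\sub K$, the first variation formula~\cite[II.3.6]{BriH} gives $\cos\angle_x(p,z)\le\eta$. By the $\CAT(0)$ law of cosines and $2\eta a\le W/2$,
\[
d(p',z)^2\ge a^2+d(x,z)^2-2\eta a\,d(x,z)\ge a^2+W^2/2.
\]
This proves~\eqref{eq:newsize} and shows that
\begin{equation}\label{eq:gain}
a\le\Bigl(1+\frac1{8A^2}\Bigr)^{-1/2}R'\le(1-\al_{j+1})R'.
\end{equation}

Let $b\in[x,o]$ be the point with $f_{j+1}(b)=-7W$. Then $b\in K$ and $d(x,b)\le9W$. Since $d(p,o)\le d(p,x)$, inequality~\eqref{eq:hinge} gives
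\[
d(p',b)^2\le a^2+81W^2.
\]
For $l=0,\dots,j$ put $b_l:=[x,q_l]_{W/R}$. As $d(x,q_l)\le4R$, we have $d(x,b_l)\le4W$ and $f_{j+1}(b_l)\le6W$. Let $q_l'$ be the midpoint of $b$ and $b_l$. Then $f_{j+1}(q_l')\le-W/2$. Put also $q_{j+1}':=x$.

For $1\le l\le j$, (C1) gives $d(x,p)^2-d(p,q_l)^2\ge\al R^2$, so by~\eqref{eq:hinge},
\[
d(p',b_l)^2\le a^2+16W^2-A\al W^2=a^2-84W^2.
\]
By convexity of $d(p',\cdot)^2$ we get $d(p',q_l')\le a$, and convexity of the $f_i$ gives $f_i(q_l')\le0$ for $i\ne l$. Both statements also hold for $l=j+1$. In view of~\eqref{eq:gain}, this is (C1) for the new corner. Next, $f_i(b_0)\le-\al W$ for $i\le j$. Hence $f_i(q_0')\le-\al W/2\le-\al_{j+1}R'$ for all $i\le j+1$. Moreover $d(p',q_0')\le a+9W\le2R'$. This is (C2), and the claim is proved.

Assertion (1) follows from $d(x,\Pi(x))\le a+R'$. For (2), let $y\in B(x,\tau W)$, $w:=\beta(y)$, and $z:=\Pi(y)$. For every $z'\in K'$ we have $d(w,z)\le d(w,z')$, so~\eqref{eq:quad} yields
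\[
d(p',z)^2-d(p',z')^2\le2\,d(w,p')\,d(z,z')\le2\tau R'\,d(z,z').
\]
Thus $z$ lies in the $\tau$-section of the new corner.
\end{proof}

\begin{Cor}\label{Cor:bounded}
There is an $R_*\ge1$ such that the $\eta_\nu$-section of every $\nu$-corner has diameter at most $R_*$.
\end{Cor}

\begin{proof}
Let $x\ne o$ be a point of the section. Proposition~\ref{Pro:extend} with $W=d(o,x)/8$ and $c=7W$ gives a $(\nu+1)$-corner of size at least $d(o,x)/8$. Now apply Lemma~\ref{Lem:size}.
\end{proof}

For a $j$-corner and numbers $c\ge0$ and $r>0$, we define the {\em shell}
\[
Y(c,r):=\{x\in X:\ d(x,S_{2\eta_j})\le r,\ |d(o,x)-c|\le r\}.
\]
Note that $N_s(Y(c,r))\sub Y(c,r+s)$. Put $L:=1+60A_\nu/\eta_\nu$.

\begin{Cor}\label{Cor:shell}
Consider a $j$-corner with $j<\nu$, and let $c\ge Lr$. There is a $5$-Lipschitz map $\Psi\colon X\to X$ such that for every $x\in Y(c,r)$, we have $d(x,\Psi(x))\le(L-1)r$, and $\Psi(B(x,r))$ lies in the $\eta_{j+1}$-section of some $(j+1)$-corner.
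\end{Cor}

\begin{proof}
Let $\rho\colon X\to S_{4\eta_j}$ be the map of Lemma~\ref{Lem:retract} for $\eta=2\eta_j$. Put $W:=10r/\eta_{j+1}$ and $c':=c-5r-W$. Then $c'\ge7W$. Let $\Pi$ be the map of Proposition~\ref{Pro:extend} for $W$ and $c'$, and put $\Psi:=\Pi\circ\rho$. For $x\in Y(c,r)$ we have $d(x,\rho(x))\le4r$, hence $c'+W\le d(o,\rho(x))\le c'+2W$. So $d(x,\Psi(x))\le4r+5A_jW\le(L-1)r$. Since $\rho(B(x,r))\sub B(\rho(x),\eta_{j+1}W)$, the last assertion follows as well.
\end{proof}

For $j=\nu-1$ these maps contract strongly, and we can iterate them. An {\em $s$-chain with $h$ steps} is a sequence $x_0,\dots,x_h$ with $d(x_{i-1},x_i)\le s$ for all $i$.

\begin{Cor}\label{Cor:chains}
Consider a $(\nu-1)$-corner. Let $n\ge1$ be an integer, $r\ge R_*$, $c\ge L^nr$, and $h:=\lfloor r/R_*\rfloor$. There is a $5^n$-Lipschitz map $\Psi\colon X\to X$ that moves the points of $Y(c,r)$ by at most $L^nr$ and satisfies $d(\Psi(x),\Psi(x'))\le R_*$ whenever $x,x'$ are joined by an $R_*$-chain in $Y(c,r)$ with at most $h^n$ steps.
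\end{Cor}

\begin{proof}
For $i=1,\dots,n$, let $\Psi_i$ be the map of Corollary~\ref{Cor:shell} for $Y(c,L^{i-1}r)$. It sends this shell into $Y(c,L^ir)$. By Corollary~\ref{Cor:bounded}, it sends points of the shell at distance at most $hR_*\le r$ to points at distance at most $R_*$. Keeping every $h$-th point and the endpoint, we see that $\Psi_i$ turns an $R_*$-chain with at most $h^{n-i+1}$ steps into one with at most $h^{n-i}$ steps. Take $\Psi:=\Psi_n\circ\dots\circ\Psi_1$.
\end{proof}

\section{Decomposition of currents}\label{sect:decomp}

In this section $X$ is any $\CAT(0)$ space. Part (b) below combines the region growing argument for graphs (see~\cite{LeiR}) with the removal of balls of low density, as in~\cite[3.4]{Gro-FRM} and~\cite[Section~3]{Wen-EII}.

\begin{Pro}\label{Pro:decomp}
Let $m\ge1$, $\theta\in(0,1)$, $\Lam\ge1$, and $v\ge2$. There is a number $\ell\ge\Lam$ such that every $\Sig\in\bI_{m,\cs}(X)$ with $\M(\Sig)\le v$ is a finite sum $P_0+P_1+\dots+P_J$ of integral currents supported in $\spt(\Sig)$ with
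\begin{enumerate}
\item[\rm(1)] $\sum_{a\ge0}\M(P_a)=\M(\Sig)$ and $\M(P_0)\le\theta\,\M(\Sig)$;
\item[\rm(2)] $\diam(\spt(P_a))\le\ell$ for $a\ge1$;
\item[\rm(3)] $\sum_{a\ge1}\min\{\Lam\,\M(\d P_a),\Fill(\d P_a)\}\le\theta\,\M(\Sig)+\Lam\,\M(\d\Sig)$.
\end{enumerate}
More precisely:
\begin{enumerate}
\item[\rm(a)] If $m=1$, one can take $\ell=4\Lam/\theta$.
\item[\rm(b)] If $m\ge2$, one can take $\ell=C(m,\theta)\,\Lam\log v$, and arrange that for $a\ge1$ any two points of $\spt(P_a)$ are joined by a $1$-chain in $\spt(\Sig)$ with at most $\ell$ steps.
\item[\rm(c)] If $X$ is uniformly locally amenable, one can take $\ell$ independent of $v$.
\end{enumerate}
\end{Pro}

\begin{proof}
For (a), choose finitely many of the curves from Theorem~\ref{Thm:curves} so that the sum $P_0$ of the others has mass at most $\theta\,\M(\Sig)$. Keep those of length at most $\ell$, and cut each one of length $h>\ell$ into at most $2h/\ell$ arcs of length at most $\ell$. The resulting pieces satisfy $\sum_{a\ge1}\M(\d P_a)\le\M(\d\Sig)+4\,\M(\Sig)/\ell$, which gives (3).

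For (b) and (c) we remove pieces one at a time, starting from $U_0:=\Sig$. In the $a$-th step we choose a $1$-Lipschitz function $g$ and a level $u$ at which slicing is possible, and put
\[
P_a:=U_{a-1}\on\{g\le u\},\qquad U_a:=U_{a-1}-P_a,\qquad b_a:=\M(\langle U_{a-1},g,u\rangle).
\]
Then $\M(\d P_a)+\M(\d U_a)\le\M(\d U_{a-1})+2b_a$. We will also choose weights $\Lam\ge w_1\ge w_2\ge\dots>0$ such that
\begin{equation}\label{eq:weights}
\min\{\Lam\,\M(\d P_a),\Fill(\d P_a)\}\le w_a\M(\d P_a),\qquad2w_ab_a\le\theta\,\M(P_a).
\end{equation}
Multiplying the preceding inequality by $w_a$ and summing, we obtain
\[
\sum_{a=1}^Jw_a\M(\d P_a)\le\Lam\,\M(\d\Sig)+2\sum_{a=1}^Jw_ab_a,
\]
and (3) follows. So it suffices to achieve~\eqref{eq:weights} and the size bounds, and to show that $\M(U_J)\le\theta\,\M(\Sig)$ for some $J$. Then we put $P_0:=U_J$.

Let $\mu$ denote the mass measure of the current remainder, and put $\eps:=\theta/(2\Lam)$. Call a Borel set $E$ {\em good} if $\mu(E)>0$ and $\mu(N_1(E))\le(1+\eps)\,\mu(E)$. To {\em remove} a good set means to take $g=d(\cdot,E)$ and, by~\eqref{eq:coarea}, a level $u\in(0,1)$ with $b_a\le\eps\,\mu(E)\le\eps\,\M(P_a)$. Then \eqref{eq:weights} holds with $w_a:=\Lam$, and $\spt(P_a)\sub N_1(E)$.

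For (c), consider in each step the good sets of diameter at most $s(\eps/2)$, and remove one whose measure is at least half the supremum. Suppose that the measures $\|U_a\|$ decrease to a non-zero measure $\mu_\infty$. Choose a set $E$ for $\mu_\infty$ and $\eps/2$ as in the definition of uniform local amenability. Then $E$ is good for all large $a$, so $\M(P_a)\ge\mu_\infty(E)/2$ for all large $a$, which is absurd. Thus $\M(U_a)\to0$, and $\ell:=\max\{\Lam,s(\eps/2)+2\}$ works.

For (b), put $G:=\spt(\Sig)$, $\gam:=\gam_{m-1}$, and $r_i:=2^{-i}$. Fix $\kappa\in(0,c_m)$ with $2^{m+2}\gam\,\kappa^{1/m}\le\theta$. We proceed in phases $i=0,1,2,\dots$. Phase $i$ lasts as long as there is an $x\in G$ with
\[
\mu(B(x,r_i))\ge\kappa\,r_i^m.
\]
Each of its steps will remove at least this much mass, so each phase is finite.

In phase $0$, given such an $x$, put $E_0:=G\cap B(x,1)$ and $E_{t+1}:=G\cap N_1(E_t)$. Since $\mu(E_0)\ge\kappa$ and $\mu(X)\le v$, some $E_t$ with $t\le\log(v/\kappa)/\log(1+\eps)$ is good. We remove it. The piece is supported in $E_{t+1}$. As the sets $E_t$ are compact, each point of $E_{t+1}$ is joined to $x$ by a $1$-chain in $G$ with $t+2$ steps. This gives the stated value of $\ell$.

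In phase $i\ge1$ we have $\mu(B(x,2r_i))<2^m\kappa\,r_i^m$, because phase $i-1$ has ended. Take $g=d(x,\cdot)$ and a level $u\in(r_i,2r_i)$ with
\[
b_a\le2^m\kappa\,r_i^{m-1}\le2^m\,\M(P_a)/r_i.
\]
The piece lies in $B(x,1)$. We have $\Fill(\d P_a)\le\M(P_a)\le2^m\kappa\,r_i^m$, and $\Fill(\d P_a)^{1-1/m}\le\gam\,\M(\d P_a)$ by Theorem~\ref{Thm:fill}. Hence
\[
\Fill(\d P_a)\le w_a\,\M(\d P_a)\qquad\text{for }w_a:=2\gam\,\kappa^{1/m}r_i\le1.
\]
By the choice of $\kappa$, the second inequality in~\eqref{eq:weights} holds too.

The remainders are the restrictions of $\Sig$ to a decreasing sequence of Borel sets. The restriction $U_\infty$ to their intersection is integer rectifiable and satisfies $\|U_\infty\|(B(x,r_i))<\kappa\,r_i^m$ for all $x\in G$ and all $i$. By~\eqref{eq:density}, $U_\infty=0$. So the mass of the remainder is at most $\theta\,\M(\Sig)$ after finitely many steps.
\end{proof}

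\section{Proof of the main results}\label{sect:main}

Let $k\ge\nu\ge1$, and let $X$ be a $\CAT(0)$ space of asymptotic rank at most $\nu$. For $0\le j\le\nu$ and $v\ge2$, let $\Lam_j(v)\in[1,\infty]$ be the least number such that
\[
\Fill(T)\le\Lam_j(v)\,\M(T)
\]
for all $(k-j)$-cycles $T$ of mass at most $v$ that are supported in the $\eta_j$-section of some $j$-corner. The sections of $0$-corners equal $X$, so our aim is to bound $\Lam_0$. By Corollary~\ref{Cor:bounded} and Theorem~\ref{Thm:fill},
\begin{equation}\label{eq:base}
\Lam_\nu(v)\le R_*.
\end{equation}

Fix an integer $n\ge1$. The constants $C_1,C_2,C_3$ and $\theta_0$ below depend only on $k$, $\nu$, and $n$. Let $j<\nu$ and $m:=k-j\ge1$. Given $\theta\in(0,1)$ and $v\ge2$, we call $D$ an {\em admissible scale for $(\theta,v)$} in each of the following two cases.
\begin{enumerate}
\item[(i)] $D=\ell$, where $\ell$ is given by Proposition~\ref{Pro:decomp} for $m$, $\theta$, $v$, and some finite $\Lam\ge\Lam_{j+1}(5^kv)$.
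\item[(ii)] $j=\nu-1$, $m\ge2$, and $D=R_*(1+\ell^{1/n})$, where $\ell$ is given by Proposition~\ref{Pro:decomp}(b) for $m$, $\theta$, $v$, and $\Lam=R_*$.
\end{enumerate}
In both cases $D\ge\Lam\ge1$. We first show that a current in a shell can be replaced by a much smaller one.

\begin{Lem}\label{Lem:replace}
There is a constant $C_1\ge1$ with the following property. Let $D$ be admissible for $(\theta,v)$, consider a $j$-corner, and let $r\ge D$ and $c\ge0$. For every $\Sig\in\bI_{m,\cs}(X)$ with support in $Y(c,r)$ and $\M(\Sig)\le v$ there is a $\Sig'\in\bI_{m,\cs}(X)$ with support in $Y(c,C_1r)$ such that $\d\Sig'=\d\Sig$ and
\[
\M(\Sig')\le C_1\bigl(\theta\,\M(\Sig)+r\,\M(\d\Sig)\bigr).
\]
If $\d\Sig=0$, then in addition $\Fill(\Sig-\Sig')\le C_1r\,\M(\Sig)$.
\end{Lem}

\begin{proof}
Put $L_1:=L^n\ge5^n$. If $c<L_1r$, then $\Sig$ is supported in $B(o,(L_1+1)r)$, which is contained in $Y(c,(L_1+1)r)$. Let $\Sig'$ be a minimizing filling of $\d\Sig$ in this ball. All assertions follow from Theorem~\ref{Thm:fill}.

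Now let $c\ge L_1r$. Decompose $\Sig=P_0+\dots+P_J$ by Proposition~\ref{Pro:decomp}, with the parameters defining $D$. Let $\Psi$ be the map of Corollary~\ref{Cor:shell} in case (i), and that of Corollary~\ref{Cor:chains} in case (ii). It is $L_1$-Lipschitz and moves the points of $\spt(\Sig)$ by at most $L_1r$. We claim that for $a\ge1$, the set $\Psi(\spt(P_a))$ has diameter at most $L_1r$, and
\begin{equation}\label{eq:pieces}
\Fill(\Psi_\#\d P_a)\le L_1^m\min\{\Lam\,\M(\d P_a),\Fill(\d P_a)\}.
\end{equation}
The bound by $L_1^m\Fill(\d P_a)$ is clear. If $\M(\d P_a)>\M(P_a)$, then $\Fill(\d P_a)$ is the smaller term and~\eqref{eq:pieces} follows. For the other bound we may therefore assume that $\M(\d P_a)\le v$.

In case (i), $\spt(P_a)$ has diameter at most $r$. Its image has diameter at most $5r$ and lies in the $\eta_{j+1}$-section of a $(j+1)$-corner. The $(m-1)$-cycle $\Psi_\#\d P_a$ has mass at most $5^kv$, so~\eqref{eq:pieces} follows from $\Lam\ge\Lam_{j+1}(5^kv)$. In case (ii), $\lfloor r/R_*\rfloor^n\ge\ell$. So $\Psi(\spt(P_a))$ has diameter at most $R_*=\Lam\le r$ by Corollary~\ref{Cor:chains}, and~\eqref{eq:pieces} follows from Theorem~\ref{Thm:fill}. This proves the claim.

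For $a\ge1$ with $P_a\ne0$, let $F_a$ be a minimizing filling of $\Psi_\#\d P_a$ supported in a ball of radius $L_1r$ centered in $\Psi(\spt(P_a))$; zero pieces are discarded. Write $\Psi_\#\Sig-\Sig=\d H+Q$ as in Proposition~\ref{Pro:homotopy}, and put
\[
\Sig':=\Psi_\#P_0+\sum_{a\ge1}F_a-Q.
\]
Then $\d\Sig'=\Psi_\#\d\Sig-\d Q=\d\Sig$, and $\spt(\Sig')\sub N_{2L_1r}(\spt(\Sig))$. By~\eqref{eq:pieces}, Proposition~\ref{Pro:decomp}, and $\Lam\le r$,
\[
\M(\Sig')\le2L_1^m\theta\,\M(\Sig)+(m+1)L_1^m\,r\,\M(\d\Sig).
\]
Finally,
\[
\Sig-\Sig'=-\d H+\sum_{a\ge1}(\Psi_\#P_a-F_a).
\]
The cycle $\Psi_\#P_a-F_a$ lies in a ball of radius $L_1r$ and has mass at most $2L_1^m\,\M(P_a)$, as $F_a$ is minimizing. Theorem~\ref{Thm:fill} and the bound on $\M(H)$ give $\Fill(\Sig-\Sig')\le(m+3)L_1^{m+1}r\,\M(\Sig)$.
\end{proof}

Since $C_1$ does not depend on $\theta$, the replacement can be iterated.

\begin{Lem}\label{Lem:shell}
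Let $\theta\le1/(2C_1^2)$, let $D$ be admissible for $(\theta,v)$, and let $r\ge D$. Every $m$-cycle $Z$ of mass at most $v$ supported in a shell $Y(c,r)$ of a $j$-corner satisfies $\Fill(Z)\le2C_1r\,\M(Z)$.
\end{Lem}

\begin{proof}
Starting from $Z_0:=Z$, Lemma~\ref{Lem:replace} gives cycles $Z_i$ supported in $Y(c,C_1^ir)$ with $\M(Z_i)\le(C_1\theta)^i\,\M(Z)$ and
\[
\Fill(Z_i-Z_{i+1})\le C_1r\,(C_1^2\theta)^i\,\M(Z)\le2^{-i}C_1r\,\M(Z).
\]
By Theorem~\ref{Thm:fill}, $\Fill(Z_i)\to0$. Now sum over $i$.
\end{proof}

We come to the induction step.

\begin{Pro}\label{Pro:step}
There are constants $\theta_0\in(0,1)$ and $C_2,C_3\ge1$ such that $\Lam_j(v)\le C_3D$ whenever $D$ is admissible for $(\theta_0,C_2v^2)$.
\end{Pro}

\begin{proof}
Let $\theta\le1/(2C_1^2)$, and let $D$ be admissible for $(\theta,C_2v^2)$; the constants $C_2$ and $\theta$ will be fixed below. Let $T$ be an $m$-cycle of mass at most $v$ in the section $S_{\eta_j}$ of a $j$-corner. Push a minimizing filling of $T$ forward by the map $\rho\colon X\to S_{2\eta_j}$ of Lemma~\ref{Lem:retract}, which fixes $\spt(T)$. We get a filling $V$ of $T$ supported in $S_{2\eta_j}$ with
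\[
\M(V)\le5^{m+1}\Fill(T)\le5^{m+1}\gam_m v^2.
\]

For $i\ge0$ let $O_i:=\{iD<d(o,\cdot)<(i+1)D\}$. By~\eqref{eq:coarea} and Markov's inequality there is a $c_i\in(iD,(i+1)D)$ such that
\[
T_i:=T\on B(o,c_i)\quad\text{and}\quad\Sig_i:=\langle V,d(o,\cdot),c_i\rangle
\]
are integral currents with $\M(\Sig_i)\le3\,\|V\|(O_i)/D$ and $\M(\d T_i)\le3\,\|T\|(O_i)/D$. Note that $\d\Sig_i=-\d T_i$ and $\spt(\Sig_i)\sub Y(c_i,D)$. If $C_2$ is large enough, Lemma~\ref{Lem:replace} applies to $\Sig_i$ with $r=D$. It gives currents $\Sig_i'$ supported in $Y(c_i,C_1D)$ such that $T_i+\Sig_i'$ is a cycle and
\[
\sum_i\M(\Sig_i')\le3C_1\bigl(\theta\,\M(V)/D+\M(T)\bigr).
\]
For large $i$ we have $T_i=T$ and $\Sig_i'=0$. Put $T_{-1}:=\Sig_{-1}':=0$ and
\[
Z_i:=(T_i+\Sig_i')-(T_{i-1}+\Sig_{i-1}').
\]
These are cycles, almost all zero, with sum $T$. The support of $Z_i$ lies in $Y(c_i,(C_1+2)D)$, and
\begin{equation}\label{eq:total}
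\sum_i\M(Z_i)\le(1+6C_1)\,\M(T)+6C_1\theta\,\M(V)/D.
\end{equation}
Since $\theta\le1\le D$, we can fix $C_2$, independently of $\theta$ and $D$, so that both the right side of~\eqref{eq:total} and $3\,\M(V)$ are at most $C_2v^2$. Applying Lemma~\ref{Lem:shell} to each $Z_i$, we obtain
\[
\Fill(T)\le C'\bigl(D\,\M(T)+\theta\Fill(T)\bigr)
\]
with $C':=14\cdot5^{k+1}C_1^2(C_1+2)$. For $\theta=\theta_0:=1/(2C')$ the last term can be absorbed, and $\Fill(T)\le2C'D\,\M(T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Here $C$ denotes constants depending on $k$, $\nu$, $n$, and $R_*$. We start with $j=\nu-1$. If $k=\nu$, take $n=1$. Then $m=1$, and by~\eqref{eq:base} and Proposition~\ref{Pro:decomp}(a), the scale $4R_*/\theta_0$ is admissible of type (i). So Proposition~\ref{Pro:step} gives $\Lam_{\nu-1}(v)\le C$. If $k>\nu$, take $n\ge1/\del$. Then $m\ge2$, and a scale of type (ii) gives $\Lam_{\nu-1}(v)\le C(\log v)^{1/n}$. In both cases
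\[
\Lam_{\nu-1}(v)\le C(\log v)^\del.
\]
For $j\le\nu-2$ we have $m\ge2$. Proposition~\ref{Pro:decomp}(b) and a scale of type (i) give
\[
\Lam_j(v)\le C\,\Lam_{j+1}(5^kC_2v^2)\,\log v.
\]
Hence $\Lam_0(v)\le C(\log v)^{\nu-1+\del}$ for $v\ge2$, where the constants may now also depend on $\del$. Take $v=2+\M(T)$, and let $V$ be a minimizing filling of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:linear}]
Take $n=1$. The function $\Lam_\nu$ is bounded by~\eqref{eq:base}. If $\Lam_{j+1}$ is bounded by $\Lam$, then Proposition~\ref{Pro:decomp}(c) provides a scale of type (i) that is admissible for $(\theta_0,v)$ for all $v$. So $\Lam_j$ is bounded, by Proposition~\ref{Pro:step}. After $\nu$ steps we find that $\Lam_0$ is bounded.
\end{proof}

\section{Lower bounds}\label{sect:lower}

The following examples are those of Stadler~\cite{Sta-F}, with his hyperbolic surfaces replaced by hyperbolic $k$-manifolds. They show that a logarithm is needed above the rank as well.

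\begin{Pro}\label{Pro:lower}
For every $k\ge2$ there are a proper $\CAT(0)$ space $X$ of asymptotic rank at most $2$, a constant $c>0$, and $k$-cycles $T_i$ in $X$ with $\M(T_i)\to\infty$ and $\Fill(T_i)\ge c\,\M(T_i)\log\M(T_i)$.
\end{Pro}

\begin{proof}
There are closed oriented hyperbolic $k$-manifolds $M_i$ with $\vol(M_i)\to\infty$ whose injectivity radii $\pi L_i$ are at least a constant times $\log\vol(M_i)$; congruence coverings of an arithmetic manifold have this property~\cite{Mur}. The rescaled manifold $Z_i:=L_i^{-1}M_i$ is $\CAT(1)$, so its Euclidean cone is $\CAT(0)$~\cite[II.4.16, II.3.14]{BriH}. Let $K_i$ be the ball of radius $L_i$ around the tip. Attach the tip of $K_i$ to the point $i$ of a half-line $I$. The resulting space $X$ is proper and $\CAT(0)$.

Let $V_i$ be the current given by the oriented cone $K_i$, and put $T_i:=\d V_i$. Then $\M(T_i)=\vol(M_i)$ and $\M(V_i)=L_i\vol(M_i)/(k+1)$. As $X$ has Hausdorff dimension $k+1$, it carries no non-zero integral $(k+2)$-currents. By Theorem~\ref{Thm:fill}, all $(k+1)$-cycles vanish. So $V_i$ is the only filling of $T_i$, and the lower bound follows.

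Suppose that an ultralimit of spaces $(X,\lam_ld)$ with $\lam_l\to0$ contains a Euclidean $3$-ball. The limit of $I$ is at most one-dimensional, so the ball has an interior point represented by points $z_l\in K_{i(l)}$ whose distances $r_l$ from the tips satisfy $\lim\lam_lr_l>0$. The cone metric is
\[
d((r,u),(r',u'))^2=(r-r')^2+4rr'\sin^2\bigl(\min\{d(u,u'),\pi\}/2\bigr),
\]
and balls of radius $1$ in $Z_i$ are isometric to balls in $L_i^{-1}\mathbb H^k$. Hence $B(z_l,r_l/10)$, with the metric $\lam_ld$, embeds with a uniform bi-Lipschitz constant into $\R\times a_l\mathbb H^k$, where $a_l=\lam_lr_l/L_{i(l)}\le\lam_l\to0$. In the limit, a Euclidean $3$-ball embeds into the product of $\R$ and an $\R$-tree. This is impossible, since compact subsets of such a product have dimension at most $2$.
\end{proof}

\end{document}
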